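# Squarefree discriminants with a power saving independent of the degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $n\ge3$. For $f=f_nx^n+\dots+f_0\in\mathbb Z[x]$, let $\Delta(f)$ be the discriminant of the binary form $y^nf(x/y)$, and let $R_f$ be the associated ring of rank $n$. For monic $f$ this ring is $\mathbb Z[x]/(f)$. We consider two families.

* **Binary forms:** all $|f_i|<X$. Put $D=n+1$. Put $N=n$ for odd $n$ and $N=n+1$ for even $n$.
* **Monic polynomials:** $f_n=1$ and $|f_i|<X$ for $i<n$. Put $D=N=n$.

In both cases set
$$\eta=\frac12-\frac1{2N}\ \ge\ \frac13 .$$
Let $\alpha$ and $\beta$ be the products over all primes $\ell$ of the $\ell$-adic densities, within the family, of the conditions "$\ell^2\nmid\Delta(f)$" and "$R_f$ is maximal at $\ell$". These constants are positive and are given in [1, 2]. In particular, $\beta=1/(\zeta(2)\zeta(3))$ for binary forms and $\beta=6/\pi^2$ for monic polynomials.

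### Previous results

Bhargava, Shankar and Wang [2] proved that binary forms with squarefree discriminant have density $\alpha$, and that those with $R_f$ maximal have density $\beta$. Their error term saves $X^{1/(5n)}$ for odd $n$ and $X^{1/(88n^6)}$ for even $n$. These are the exponents in the arXiv version; as I recall it, the journal version has $1/(2n)$ for odd $n$. I know of no stronger result for general $n$.

For monic polynomials, they proved the corresponding statements for the weighted height $\max|f_{n-i}|^{1/i}$ [1]. For the naive height $\max|f_i|$, I know of no earlier proof that the densities exist for general $n$.

They also constructed $\gg Z^{1/2+1/(n-1)}$ degree-$n$ $S_n$-fields with absolute discriminant at most $Z$ [2]. For $n\ge6$, Patil [7] increased this exponent by $O(n^{-4})$.

### New results

Implied constants depend on $n$ and $\epsilon$.

**Theorem 1.** In either family,
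$$\#\{f:\Delta(f)\text{ squarefree}\}=\alpha(2X)^D+O(X^{D-\eta+\epsilon}),$$
$$\#\{f:R_f\text{ maximal}\}=\beta(2X)^D+O(X^{D-\eta+\epsilon}).$$

Thus the exponent saved tends to $1/2$ as $n$ grows, for both parities of $n$. The theorem rests on the following tail estimate.

**Theorem 2.** In either family, for $M\ge1$,
$$\#\{f: m^2\mid\Delta(f)\text{ for some squarefree }m>M\}\ll X^{D+\epsilon}\left(M^{-1}+X^{-\eta}\right).$$

**Theorem 3.** Let $n\ge6$, and take $\eta$ as for binary forms. The number of degree-$n$ $S_n$-fields of any given signature, with squarefree discriminant of absolute value at most $Z$, is
$$\gg Z^{\frac12+\frac1{n-1-\eta}-\epsilon}\qquad(Z\to\infty).$$

For $n=6$ and $n=7$ the exponents are $0.71875$ and $0.6794\ldots$. The exponents in [7] are $0.700000002\ldots$ and $0.6668\ldots$.

### Method and quoted results

Following [1, 2], we lift $f$ to a pencil of integral symmetric matrices and count pencils. The entries typically have size $Y=X^{1/N}$, and the ordinary large sieve saves only $Y^{1/2}$. The main new ingredient is a sieve that saves $Y^{(N-1)/2}$ (§2). The second is an integral formula that handles all the cusps at once (§4). The idea of obtaining extra fields from forms whose discriminant has a square factor is Patil's [7].

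Besides the basic geometry of numbers, we use three known results.

* **(Q1)** For $\rho<k$, there are $O(Y^{k\rho/2+\epsilon})$ symmetric integer $k\times k$ matrices of rank $\rho$ with entries bounded by $Y$ ([5]; see also [2, Theorem 5.1]).
* **(Q2)** All but $O(X^{D-1/2}\log X)$ members of either family have degree $n$ and Galois group $S_n$ [4, 6].
* **(Q3)** Fix a closed subscheme of $\mathbb A^D_{\mathbb Z}$ of codimension 2. The number of integer points of $[-X,X]^D$ that lie on it modulo some prime greater than $M$ is $O(X^D/M+X^{D-1})$ [3, Theorem 3.3].

Write $\mathrm e(x)=e^{2\pi ix}$, $x^+=\max(x,0)$ and $\langle B,\xi\rangle=\operatorname{tr}(B\xi)$. For a matrix or vector, $|\cdot|$ is the largest absolute value of an entry.

## 2. A large sieve for pencils

In Lemmas 4 and 5 and Proposition 6, let $k=N-1\ge2$, $Y\ge1$ and $L=N!\,Y^{k/2}$. Throughout this section, $\ell$ runs over the primes in $(L,2L]$.

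For $\Xi\in\mathrm{Sym}_d(\mathbb Q)$, put $\nu(\Xi)=[\mathbb Z^d+\Xi\mathbb Z^d:\mathbb Z^d]$. The next lemma counts matrices by their row spaces, as in [5].

**Lemma 4.** If $Q\asymp Y^k$, there are $O(Q^{(k+1)/2+\epsilon})$ matrices $\Xi\in \mathrm{Sym}_k(\mathbb Q)$ with $|\Xi|\le1/Y$ and $\nu(\Xi)\le Q$.

*Proof.* First, there are $O(h^{d+\epsilon})$ classes in $\mathrm{Sym}_d(\mathbb Q/\mathbb Z)$ with $\nu=h$. Indeed, such a class is a nondegenerate pairing on a quotient $H$ of $\mathbb Z^d$ of order $h$. There are $O(h^\epsilon)$ isomorphism types of $H$, at most $h^d/\#\mathrm{Aut}H$ quotients of each type, and at most $\#\mathrm{Aut}H$ such pairings on each.

Let $\Xi$ have rank $d\ge1$, and let $\Xi_1$ be its restriction to $\Xi\mathbb R^k$. Give this space the norm $\|w\|^2=w^{\mathsf T}(\Xi_1^2)^{-1/2}w$, so that $|w|\ll Y^{-1/2}\|w\|$. Let the columns of $W$ be a reduced basis of $\Xi\mathbb R^k\cap\mathbb Z^k$. Their norms are $\asymp\mu_i$ for some powers of two $\mu_i\gg Y^{1/2}$. Put $C=W^{\mathsf T}\Xi_1^{-1}W$ and $P=\prod\mu_i^2$. Then
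$$\Xi=WC^{-1}W^{\mathsf T},\qquad C_{ij}\ll\mu_i\mu_j,\qquad|\det C|\asymp P .$$

The columns of $W$ extend to a basis of $\mathbb Z^k$. Hence $C$ is rational and
$$\nu(\Xi)=\nu(C^{-1})=\nu(C)\,|\det C|.$$
Thus $\nu(C)\ll Q/P$ and $Y^d\ll P\ll Q$. In particular, there are $O(Q^\epsilon)$ choices for the $\mu_i$.

For each choice there are $\ll(P/Y^d)^{k/2}$ matrices $W$, and $\ll Q^\epsilon(Q/P)^{d+1}P^{(d+1)/2}$ matrices $C$. The product is
$$\ll Q^{(k+1)/2+\epsilon}(P/Q)^{(k-d-1)/2}.$$
The last factor is $O(1)$ if $d<k$. It is also $O(1)$ if $d=k$, since then $P\asymp Q$. ∎

**Lemma 5.** Consider the points $\xi/\ell\in\mathrm{Sym}_k(\mathbb R/\mathbb Z)$, where $\xi\in \mathrm{Sym}_k(\mathbb F_\ell)$ has rank one. For a small constant $c>0$, there are $O(L^{k+1+\epsilon})$ pairs of these points within distance $c/Y$.

*Proof.* For distinct primes $\ell,\ell'$, the difference $\xi/\ell-\xi'/\ell'$ has $\nu=\ell\ell'$ and determines the pair up to two choices. Lemma 4 bounds the number of these pairs.

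For equal primes, note that each close pair contributes $\gg Y^{k(k+1)}$ to
$$\sum_{\operatorname{rk}\xi,\ \operatorname{rk}\xi'\le1}\Big|\sum_{0\le B_{ij}\le Y}\mathrm e(\langle B,\xi-\xi'\rangle/\ell)\Big|^2,$$
where $B$ is integral and symmetric. Expanding the square, we find that the number of such pairs is
$$\ll Y^{-k(k+1)/2}\sum_{|B|\le Y}\sum_\ell\Big|\sum_{\operatorname{rk}\xi\le1}\mathrm e(\langle B,\xi\rangle/\ell)\Big|^2 .$$

The innermost sum is the mean over $t\in\mathbb F_\ell^\times$ of the Gauss sum $\sum_v\mathrm e(t\,v^{\mathsf T}Bv/\ell)$. Its squared modulus is therefore at most $\ell^{k+j_\ell}$, where $j_\ell$ is the corank of $B$ modulo $\ell$.

Let $j$ be the corank of $B$ over $\mathbb Q$. Then $\prod_\ell\ell^{j_\ell-j}$ divides a nonzero minor of $B$, of absolute value at most $k!\,Y^k\le L^2$. So $\sum_\ell(j_\ell-j)\le1$, and $\sum_\ell\ell^{k+j_\ell}\ll L^{k+j+1}$. By (Q1), the number of $B$ of corank $j$ is $\ll Y^{k(k+1)/2}L^{-j+\epsilon}$. Summing over $j$ proves the lemma. ∎

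Let $\chi_\ell$ be the Legendre symbol and $\tau_\ell=\sum_{x\bmod\ell}\mathrm e(x^2/\ell)$. For $S\in\mathrm{Sym}_N(\mathbb F_\ell)$, define
$$\psi_\ell(S)=\frac1{\ell(\ell-1)\tau_\ell^{k}}\sum_{t\in\mathbb F_\ell^\times}\chi_\ell(t)^{k}\sum_{v\in\mathbb F_\ell^N}\mathrm e(t\,v^{\mathsf T}Sv/\ell).$$
Let $\det'S$ be the determinant, modulo squares, of the nondegenerate part of $S$. If $S$ has rank $\rho$, the inner sum equals $\ell^{N-\rho}\tau_\ell^\rho\chi_\ell(t)^\rho\chi_\ell(\det'S)$. Hence
$$\psi_\ell(S)=\begin{cases}0&\text{if the corank of $S$ is even},\\ \chi_\ell(\det'S)&\text{if the corank of $S$ is }1.\end{cases}\tag{1}$$

**Proposition 6.** Let $A\in\mathrm{Sym}_N(\mathbb Z)$ have coprime entries, and let $|c_\ell|\le1$. For any cube $\mathcal C\subset\mathrm{Sym}_N(\mathbb Z)$ of side $Y$,
$$\sum_{B\in\mathcal C}\Big|\sum_\ell c_\ell\sum_{r\bmod \ell}\psi_\ell(rA-B)\Big|^2\ll Y^{N(N+1)/2}L^{1+\epsilon},$$
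uniformly in $A$ and $\mathcal C$.

*Proof.* Put $\xi=tvv^{\mathsf T}$ and sum over $r$. This gives
$$\sum_r\psi_\ell(rA-B)=\sum_{\operatorname{rk}\xi\le1,\ \langle A,\xi\rangle=0}c_{\ell,\xi}\,\mathrm e(-\langle B,\xi\rangle/\ell),\qquad|c_{\ell,\xi}|\le\ell^{-k/2}.$$
The terms $\xi=0$ add up to $O(1)$ over all $\ell$, so we drop them.

For each $\ell$ there is a vector $w\in\{0,1\}^N$ with $\ell\nmid w^{\mathsf T}Aw$. By Cauchy–Schwarz, we may assume that one $w$ works for all $\ell$. After a fixed unimodular change of basis, which sends $\mathcal C$ into $O(1)$ cubes, we may assume that $\ell\nmid A_{NN}$.

Then $v^{\mathsf T}Av=0$ is a quadratic equation for $v_N$, and $v\ne0$ implies $(v_1,\dots,v_k)\ne0$. So the upper left $k\times k$ block of $\xi$ has rank one and determines $\xi$ up to two choices.

Majorize $\mathcal C$ by a nonnegative Schwartz function at scale $Y$ whose Fourier transform is supported within $c/(2Y)$ of the origin. Expand the square and apply Poisson summation. The result is $\ll Y^{N(N+1)/2}L^{-k}$ times the number of pairs for which $2\xi/\ell$ and $2\xi'/\ell'$ are within $c/Y$. Lemma 5, applied to the $k\times k$ blocks, bounds this number by $O(L^{k+1+\epsilon})$. ∎

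We also need most $f$ to have many roots modulo the sieving primes. Let $\rho_f(\ell)$ be the number of roots of $f$ in $\mathbb F_\ell$.

**Lemma 7.** If $X^\epsilon\le L\le X^{1/2}$, then all but $O(X^{D-1/2+\epsilon})$ members of the family satisfy
$$\sum_\ell\rho_f(\ell)\ge \frac{L}{4\log L}.$$

*Proof.* Fix $f_3,\dots,f_n$ with $f_n\ne0$, and omit the $O(\log X)$ primes dividing $f_n$. Put $x_\ell=\rho_f(\ell)-1=O(1)$ and $S=\sum x_\ell$. Let $j=\lfloor\log X/\log L\rfloor$, so that $X^{1/2}\le L^j\le X$.

Let $\mathbb E$ denote the average over $(f_0,f_1,f_2)$ against a nonnegative majorant of $[-X,X]^3$ whose Fourier transform is supported within $c'/X$ of the origin. Here $c'$ is small in terms of $j$. If $q$ is a product of $2j$ distinct primes $\ell$, then
$$\prod_{\ell\mid q}x_\ell=\frac1q\sum_{t\in(\mathbb Z/q)^\times}\ \sum_{r\bmod q}\mathrm e(tf(r)/q).$$

By Poisson summation, a term has nonzero average only if $(t,tr,tr^2)$ is congruent modulo $q$ to an integer vector $y\ne0$ with $|y|\le c'q/X$. Since $q\le4^jX^2$, the congruence $y_0y_2\equiv y_1^2\pmod q$ is then an equality. There are $\ll qX^{-1+\epsilon}$ such $y$. Therefore $\mathbb E\prod_{\ell\mid q}x_\ell\ll X^{-1+\epsilon}$.

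Let $\sigma$ be the elementary symmetric function of degree $2j$ in the $x_\ell$. The power sums of degrees $2,\dots,2j$ are $O(L)$, so Newton's identities give
$$(2j)!\,\sigma=S^{2j}+O\Big(\sum_{i\le2j-2}|S|^iL^{j-i/2}\Big).$$
Thus $S^{2j}\le2(2j)!\,\sigma+O(L^j)$, and $\mathbb ES^{2j}\ll L^{2j}X^{-1/2+\epsilon}$. Markov's inequality and the prime number theorem finish the proof. ∎

## 3. The pencil attached to a square factor

Put $g=\lfloor n/2\rfloor$ and $G=2f_n\,\partial\Delta/\partial f_0$. Call a squarefree $m$ **weak** for $f$ if $m^2\mid\Delta(f)$ and $\gcd(m,G(f))=1$.

In §§3–4, $f$ has degree $n$ and Galois group $S_n$, and $m$ is weak for $f$. We distinguish three cases:

* **I:** binary forms, $n$ odd.
* **II:** binary forms, $n$ even.
* **III:** monic polynomials.

Let $\ell\mid m$. If $f\bmod\ell$ had a triple root or two double roots, the Sylvester matrix of $f,f'$ would have corank at least 2 modulo $\ell$, forcing $\ell\mid G(f)$. So there is exactly one multiple root, and it is double. By Hensel's lemma it lifts to a root $r\in\mathbb Z_\ell$ of $f'$. Expanding $\Delta(f-f(r))=0$ gives $\Delta(f)\equiv f(r)\,\partial\Delta/\partial f_0 \pmod{\ell^2}$, so $\ell^2\mid f(r)$. By the Chinese remainder theorem, there is $r\in\mathbb Z$ with
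$$f(x)=\sum_iF_i(x-r)^i,\qquad m^2\mid F_0,\quad m^2\mid F_1.$$

### The lattice

Let $U$ be the space of rational polynomials in $z$ of degree less than $g$, with basis $d_i=z^i$. Let $E$ be the dual of the space of polynomials of degree at most $g$, with basis $e_0,\dots,e_g$ dual to the $z^j$. Define a symmetric pencil $\Pi=xA-B$ on $U\oplus E$ by
$$\Pi(U,U)=0,\qquad\Pi(u,\phi)=\phi((x-z)u),\qquad\Pi(e_i,e_j)=\delta_{ij}(f_{2i+1}x+f_{2i}),$$
where $f_{n+1}=0$. The evaluation functional $\mathrm{ev}_x=\sum x^je_j$ is orthogonal to $U$, and $\Pi(\mathrm{ev}_x,\mathrm{ev}_x)=f(x)$.

For $J\in\mathrm{Hom}(E,U)$, the substitution $\phi\mapsto\phi+J\phi$ adds $\Pi(J\phi,\phi')+\Pi(\phi,J\phi')$ to $\Pi|_E$. This added pencil vanishes at $(\mathrm{ev}_x,\mathrm{ev}_x)$. It is zero only for $J=0$, as one sees by taking $\phi=\mathrm{ev}_x$. The symmetric pencils on $E$ vanishing at $(\mathrm{ev}_x,\mathrm{ev}_x)$ form a space of dimension
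$$(g+1)(g+2)-(2g+2)=\dim\mathrm{Hom}(E,U),$$
so all of them arise in this way.

Now put $d_i'=(z-r)^i$. By the previous paragraph, we can add elements of $U$ to the basis dual to the $(z-r)^j$ to obtain vectors $e'_j$ with
$$\Pi(d_i',e_j')=(x-r)\delta_{ij}-\delta_{i+1,j},\qquad\Pi(e_i',e_j')=\delta_{ij}\big(F_{2i+1}(x-r)+F_{2i}\big).$$
In this basis, the principal minor omitting $e_0'$ is $(-1)^g$, and $\det\Pi=(-1)^gf(x)$. Let
$$\Gamma=\langle md_0',\,d_1',\dots,d'_{g-1},\ e_0'/m,\,e_1',\dots,e_g'\rangle_{\mathbb Z}.$$

Both $A$ and $B$ are integral on $\Gamma$. The lattice $\Gamma$ has the same covolume as the lattice spanned by the $d_i$ and $e_j$. For the form $A$, it is the orthogonal sum of $g$ unimodular planes and $\mathbb Ze_g'$, with $A(e_g',e_g')=f_{2g+1}$. For even $n$, the vector $e_g'=e_g$ spans $\ker A$, and $\Pi(e_g,e_g)=f_n$.

In Case III with $n$ even, $\mathbb Ze_g$ is therefore an orthogonal summand for $\Pi$. In that case we *replace $\Gamma$ by the complementary summand*. Its ambient space has basis
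$$d_0,\dots,d_{g-2},\quad \tilde d=d_{g-1}+e_g,\quad e_0,\dots,e_{g-1},$$
and $\Pi(\tilde d,\tilde d)=-1$.

In all cases, $\Gamma$ now has rank $N$, the Gram matrix of $A$ has coprime entries, and $\det\Pi=(-1)^gf$.

Let $\ell$ be an odd prime. If $\ell\nmid m$, the minor above shows that at each root of $f$ modulo $\ell$, the pencil has corank 1 and $\det'=(-1)^g$. If $\ell\mid m$, the corank is at most 2, because $f$ has no triple root. By (1),
$$\sum_{L<\ell\le2L}\chi_\ell(-1)^g\sum_{x\bmod\ell}\psi_\ell(xA-B)=\sum_{L<\ell\le2L}\rho_f(\ell)+O(\log X).\tag2$$

### Norms

Declare the unprimed basis orthogonal, with $\|d_i\|=X^{-1/2}$, $\|e_j\|=X^{1/2}$ and, where it occurs, $\|\tilde d\|=1$. Then $\Gamma$ has covolume $X^{1/2}$, and the bilinear forms $A,B$ have norm $O(1)$.

Let $\pi:\Gamma\to\Gamma_0=\Gamma/\ker A$ be the projection. The lattice $\Gamma_0$ has rank $n$. We give it a norm as follows.

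* In Cases I and II, use the quotient norm.
* In Case III, modify the norm above by taking $\|e_g\|=1$ if $n$ is odd, and $\|\tilde d\|=X^{-1/2}$ if $n$ is even.

The map $\pi$ does not increase norms. In Cases II and III, $\Gamma_0$ has covolume 1, and $A$ is unimodular and of norm $O(1)$ on it.

Let $U_0$ be the image of $U$ in $V=\Gamma_0\otimes\mathbb Q$. In all cases, the displayed basis of $\Gamma$ shows that
$$\operatorname{covol}(U_0\cap\Gamma_0)=mX^{-g/2}.\tag3$$

### Recognizing $U_0$

In Case II, identify $V$ with the $B$-orthogonal complement of $e_g$. Then in all cases $T=A^{-1}B$ is an $A$-self-adjoint operator on $V$ with characteristic polynomial $f/f_n$.

Call an $A$-isotropic subspace $U'\subset V$ of dimension $g$ **special** if:

* for odd $n$, it is $B$-isotropic;
* for even $n$, it contains a hyperplane $U''$ with $B(U'',U')=0$.

The space $U_0$ is special. For even $n$, take $U''=\langle d_0,\dots,d_{g-2}\rangle$.

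**Lemma 8.** $U_0$ is the only special subspace.

*Proof.* Let $U'$ be special. For odd $n$, $TU'$ lies in the $A$-orthogonal complement $U'^\perp$, which contains $U'$ as a hyperplane. For even $n$, $TU''\subset U'^\perp=U'$. In both cases, $U'\cap T^{-1}U'$ has codimension at most 1 in $U'$.

Hence some $w\ne0$ has $w,Tw,\dots,T^{g-1}w\in U'$. These vectors form a basis of $U'$, since $f$ is irreducible. Isotropy gives $A(w,T^iw)=0$ for $0\le i\le n-2$.

The space $V$ is a line over the field $K=\mathbb Q[T]$. The nonzero functional $\gamma\mapsto A(w,\gamma w)$ on $K$ kills $1,\dots,T^{n-2}$, so it is determined up to a rational scalar. If $\gamma w$ generates a second special subspace in the same way, it follows that $\gamma^2\in\mathbb Q$. As $K$ has no quadratic subfield, $\gamma\in\mathbb Q$. ∎

## 4. Counting pencils

**Proposition 9.** The number of $f$ having a weak $m>M$ is $\ll X^{D+\epsilon}(M^{-1}+X^{-\eta})$.

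The proof occupies this section. By (Q2), we may assume that the Galois group is $S_n$. For each $f$, fix one weak $m>M$ and the associated lattices.

### Shapes

Choose integers $u_1\le\dots\le u_N$ such that the successive minima of $\Gamma$ are $\asymp e^{u_i}$.

In Cases II and III, $A$ identifies $\Gamma_0$ with its dual, up to bounded distortion. By Mahler's transference theorem, the minima of $\Gamma_0$ are $\asymp e^{v_i}$ for integers $v_1\le\dots\le v_n$ with $v_i=-v_{n+1-i}$.

Call $(u,v)$ the **shape** of $f$; in Case I there is no $v$. For $s>0$ put
$$p=\#\{i:u_i>s\},\qquad q=\#\{i:u_i<-s\},\qquad t=\#\{i:v_i<-s\}.$$
In Case I, put $t=q$. Also set
$$h=p-q,\qquad a=t-q,\qquad b=p-t.$$
By Minkowski's second theorem,
$$\int_0^\infty h\,ds=\sum u_i=\tfrac12\log X+O(1).\tag4$$

Fix a large constant $C$. Call $s$ **regular** if it is more than $C$ away from $0$ and from every $|u_i|$ and $|v_i|$. The other values of $s$ have measure $O(1)$, so they contribute $O(1)$ to all integrals below.

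For regular $s$, let $\Gamma^\pm$ and $\Gamma_0^\pm$ be the rational spans of the vectors of norm at most $e^{\pm s}$ in $\Gamma$ and $\Gamma_0$. Then
$$\dim\Gamma^-=q,\qquad\dim\Gamma^+=N-p,\qquad\dim\Gamma_0^-=t,\qquad\pi\Gamma^\pm\subset\Gamma_0^\pm.$$
In Cases II and III we also have $\dim\Gamma_0^+=n-t$.

The spaces $\Gamma^\pm$ are spanned by lattice vectors of norm $\ll e^{\pm s-C}$. By integrality, $\Gamma^-$ is orthogonal to $\Gamma^+$ for both $A$ and $B$. Likewise, $\Gamma_0^-$ is $A$-isotropic.

We claim that, for regular $s$,
$$q\le t\le p,\qquad\text{and}\qquad h\ge1\ \text{ unless }p=q=t=0.\tag5$$

Suppose $q>0$. If $p<q$, the zero block forces $\det(xA-yB)=0$. If $p=q$, it forces a square factor of degree $q$. Both are impossible, since $y^Nf(x/y)$ is squarefree. This proves (5) in Case I.

In Cases II and III, $\pi$ is injective on the $B$-isotropic space $\Gamma^-$, since in Case II we have $B(e_g,e_g)\neq0$. So $q\le t$. Also, $\pi$ maps $\Gamma_{\mathbb Q}/\Gamma^+$ onto $V/\Gamma_0^+$, so $t\le p$. This proves (5).

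By (4) and (5), all $u_i$ and $v_i$ are $O(\log X)$. Hence there are $O(X^\epsilon)$ shapes, and we may fix one.

### The count before sieving

Case III needs the following lemma.

**Lemma 10.** Let $\Lambda,\Lambda'$ be Euclidean lattices of rank $d$, with successive minima $\lambda_i$ and $\lambda_j'$. Put $R=\prod\lambda_i/\prod\lambda_j'$. The number of group isomorphisms $\Lambda\to\Lambda'$ of operator norm $O(1)$ is
$$\ll R^{d-1}\prod_{i,j}\max(1,\lambda_j'/\lambda_i)=R^{-1}\prod_{i,j}\max(1,\lambda_i/\lambda_j').$$

*Proof.* We use induction on $d$; the case $d=1$ is clear. A shortest vector $x\in\Lambda$ maps to a primitive vector $w$ with $\|w\|\ll\lambda_1$.

The minima of $\Lambda/\mathbb Zx$ are $\asymp\lambda_2,\dots,\lambda_d$. Those of $\Lambda'/\mathbb Zw$ are at most $\lambda_2',\dots,\lambda'_d$. The ratio of the covolumes of these quotients is $\asymp R\|w\|/\lambda_1$. Each isomorphism between them has $\ll\prod_{i\ge2}(\lambda_i/\|w\|)$ lifts of bounded norm. So the count is
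$$\ll R^{d-2}\prod_{i,j\ge2}\max(1,\lambda_j'/\lambda_i)\cdot\prod_{i\ge2}\frac{\lambda_i}{\lambda_1}\cdot\sum_w\frac{\lambda_1}{\|w\|}.$$

By counting multiples of each $w$, the last sum is $\ll$ the number of vectors of $\Lambda'$ of norm $O(\lambda_1)$. That number is $\ll\prod_j(\lambda_1/\lambda_j')\max(1,\lambda_j'/\lambda_1)$. Substituting gives the bound. ∎

Call a basis $(w_j)$ of $\Gamma$ **good** if $\|w_j\|\ll e^{u_j}$, with a fixed large constant. Define good bases of $\Gamma_0$ in the same way.

Starting from a reduced basis, we may add to $w_j$ any multiples $c_{ij}w_i$ with $i<j$ and $|c_{ij}|\le e^{u_j-u_i}$. This gives at least $\delta(u)^{-1}$ good bases, where
$$\delta(u)=\exp\Big(-\sum_{i<j}|u_i-u_j|\Big).$$
In a good basis, the entries of $A$ and $B$ are $O(e^{u_i+u_j})$. The number of symmetric integer matrices in this box is $\ll\mathcal B(u)$, where
$$\mathcal B(u)=\exp\sum_{i\le j}(u_i+u_j)^+.$$

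The pair of Gram matrices determines $f$. It arises from at most $2^N$ bases, since a pencil with distinct roots has $2^N$ automorphisms over $\mathbb C$. Let $\mathcal A$ be the number of Gram matrices $A$ that occur in good bases. The number of $f$ with our shape is then
$$\ll\delta(u)\,\mathcal A\,\mathcal B(u).\tag6$$

In Case I, $\mathcal A\ll\mathcal B(u)$.

In Cases II and III, write $A=W^{\mathsf T}A_0W$. Here $A_0$ is the Gram matrix in a good basis of $\Gamma_0$, and $W$ is the matrix of $\pi$, so $W_{ij}\ll e^{u_j-v_i}$. Different bases of $\Gamma_0$ give different $W$. Thus
$$\mathcal A\ll\delta(v)\,\mathcal B(v)\exp\sum_{i,j}(u_j-v_i)^+ .$$
In Case III, $W$ is unimodular. Lemma 10, applied to orthogonal lattices with sides $e^{u_j}$ and $e^{v_i}$, improves this bound by a factor $X^{-1/2}\asymp\exp(-\int h)$.

Now use the identity $(x+y)^+=\int_{\mathbb R}1_{x>s}1_{y>-s}\,ds$. With all integrals over $s>0$, it gives
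$$\log\mathcal B(u)=\int p(N+1-q),\qquad -\log\delta(u)=\int \big(p(N-p)+q(N-q)\big),$$
$$\log\mathcal B(v)=\int t(n+1-t),\qquad-\log\delta(v)=\int2t(n-t),$$
$$\sum_{i,j}(u_j-v_i)^+=\int \big(p(n-t)+t(N-q)\big).$$
Also $p^2+q^2+t^2-pq-pt-qt=h^2-ab$, and $X^D\asymp\exp\int2Dh$ by (4). Collecting terms, we obtain
$$\delta(u)\,\mathcal A\,\mathcal B(u)\ll X^D\exp\Big(-\int_0^\infty\Phi\,ds\Big),\qquad\Phi=h(N-h)+ab-t-t',\tag7$$
where $t'=t$ in Case II, and $t'=q$ in Cases I and III.

### Bounding the integral

Call $s$ **deep** if it is regular, $h=1$ and $\Phi=0$.

**Lemma 11.** For regular $s$ we have $\Phi\ge0$. Moreover, $\Phi\ge h$ unless $h=N$ or $s$ is deep.

*Proof.* From (5) and $p+q\le N$ we get $2q<N$. Together with $t\le g$, this gives $t+t'\le N-1$. That settles $h\le1$. It also settles $2\le h\le N-3$, because then $h(N-1-h)\ge N-1$.

Now let $h\ge\max(2,N-2)$. Write
$$\Phi=\big(h(N-h)-2q\big)+a(b-\iota),$$
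with $\iota=2$ in Case II and $\iota=1$ otherwise. Since $2q\le N-h$, the first term is at least $h$ if $h<N$, and is zero if $h=N$.

The second term is negative only if $a>0$ and $b<\iota$. Then we are in Case II or III, and $h\le p\le g+\iota-1$. This forces $n=4$ and leaves two possibilities:

* Case II with $(p,q,t)=(3,0,2)$, where $\Phi=4$;
* Case III with $(p,q,t)=(2,0,2)$, where $\Phi=2$.

Both satisfy $\Phi\ge h$. ∎

**Lemma 12.** If some $s_0$ is deep, then $\int_0^\infty\Phi\,ds\ge\log m-O(1)$.

*Proof.* At $s_0$ we have $t+t'=N-1$. Hence $t=g$. Also $q=g$ for odd $n$, and $q\ge g-1$ for even $n$.

We first check that $\Gamma_0^-$ is special at $s_0$. This is clear for odd $n$. Let $n$ be even.

* If $q=g$, we are in Case II. Take for $U''$ a hyperplane of $\Gamma^-$ that is $B$-orthogonal to $e_g$.
* If $q=g-1$, then $p=g$. Comparing dimensions gives $\Gamma^+=\pi^{-1}\Gamma_0^+=\pi^{-1}\Gamma_0^-$. Take $U''=\Gamma^-$.

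By Lemma 8, $U_0=\Gamma_0^-$. So $U_0$ is spanned by vectors realizing the first $g$ minima of $\Gamma_0$, and $\operatorname{covol}(U_0\cap\Gamma_0)\asymp\exp(-\int t)$. Now (3) and (4) give
$$\log m=\int_0^\infty(gh-t)\,ds+O(1).$$

It remains to show, for regular $s$ with $h\ge1$, that
$$\Phi-(gh-t)=h(N-g-h)+ab-t'\ge0 .\tag8$$

Suppose first that $p\le N-g$. Then $N-g-h\ge q$, which proves (8) when $t'=q$. In Case II we have $t'=q+a$. If $b\ge1$, the term $ab$ supplies the extra $a$. If $b=0$, then $p=t\le g$, so $h(N-g-h)\ge h(q+1)\ge q+a$.

Now suppose that $p>N-g$. Since $p(s_0)\le N-g$, we have $s<s_0$. Thus $t=g$ and $q\ge q(s_0)$. As $p+q\le N$, it follows that $n$ is even, $q=g-1$ and $p=N-g+1$. The expression in (8) is then $2g-4$ in Case II and $g-2$ in Case III. Both are nonnegative. ∎

### Proof of Proposition 9

If the shape has a deep $s$, then (6), (7) and Lemma 12 bound its contribution by $O(X^D/M)$.

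Suppose it has none. We have $h=N$ exactly when $s<u_1$. By (4) and Lemma 11, the right side of (7) is
$$\ll X^{D-1/2}e^{Nu_1^+}.$$
This suffices if $u_1\le\epsilon\log X$.

Otherwise take $Y=e^{2u_1}\ll X^{1/N}$ and $L=N!\,e^{(N-1)u_1}$. Discard the exceptions in Lemma 7. For each remaining $f$, the sum (2) is $\gg L/\log L$, in every basis of $\Gamma$.

Fix $A$, and cover the box for $B$ by $O(\mathcal B(u)Y^{-N(N+1)/2})$ cubes of side $Y$. By Proposition 6, only $O(\mathcal B(u)L^{-1+\epsilon})$ matrices $B$ can occur. So (6) improves by a factor $L^{-1+\epsilon}$, and the shape contributes
$$\ll X^{D-1/2+\epsilon}e^{Nu_1-(N-1)u_1}\ll X^{D-\frac12+\frac1{2N}+\epsilon}.\qquad∎$$

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** We may assume that $M\le X^{1/2}$. Write $m=m_1m_2$ with $m_1=\gcd(m,G(f))$, so that $m_2$ is weak. Since $\Delta$ is irreducible and does not divide $G$, the scheme $\Delta=G=0$ has codimension 2.

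If $m_2>M$, apply Proposition 9. If $m_1$ has a prime factor greater than $M$, apply (Q3). Otherwise all prime factors of $m$ are at most $M$. We may then replace $m$ by a divisor in $(M,M^2]$, and we still have $m_2\le M$.

For fixed $m_1$ and $m_2$, the polynomial $f$ lies in one of $O(m^{D+\epsilon}/(m_1^2m_2))$ classes modulo $m\le X$. Fix such a class and all coefficients except $f_0$. The condition $m_2^2\mid\Delta(f)$ then determines $f_0$ modulo $mm_2$. So the number of $f$ is
$$\ll\frac{m^{D+\epsilon}}{m_1^2m_2}\Big(\frac Xm\Big)^{D-1}\Big(\frac X{mm_2}+1\Big)\ll X^\epsilon\Big(\frac{X^D}{m^2}+\frac{X^{D-1}}{m_1}\Big).$$
Summing over $m_1$ and $m_2$ gives $O(X^{D+\epsilon}/M+X^{D-1+\epsilon}M)$, which suffices. ∎

**Proof of Theorem 1.** Detect squarefreeness by $\sum_{m^2\mid\Delta(f)}\mu(m)$, and truncate this sum at $m\le X^{1/2}$. For $\Delta(f)\ne0$, Theorem 2 and the divisor bound show that the total error is $O(X^{D-\eta+\epsilon})$. The $O(X^{D-1})$ polynomials with $\Delta(f)=0$ contribute $O(X^{D-1/2})$ to the truncated sum.

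Splitting according to whether $\ell\mid G$ shows that the condition $\ell^2\mid\Delta$ has density $O(\ell^{-2})$. So $m^2\mid\Delta$ defines $O(m^{2D-2+\epsilon})$ classes modulo $m^2$. Each class contains $(2X/m^2)^D+O((X/m^2)^{D-1})$ members of the family. Summing over $m\le X^{1/2}$ and completing the Euler product gives $\alpha(2X)^D+O(X^{D-1/2+\epsilon})$.

Non-maximality of $R_f$ at $\ell$ depends only on $f\bmod\ell^2$, and it implies $\ell^2\mid\Delta(f)$. So the same argument gives the second formula. ∎

## 6. Proof of Theorem 3

Fix $0<\kappa<\eta$ and put $P=X^\kappa$. Fix a small closed box $\Omega\subset(-1,1)^{n+1}$ of forms of the desired signature, on which $f_n\Delta\ne0$.

Let $\mathcal S$ be the set of integral $f\in X\Omega$ with Galois group $S_n$ and $\Delta(f)=p^2d$, where $p\in(P,2P]$ is a prime that is weak for $f$, and $d$ is squarefree and prime to $p$.

**The size of $\mathcal S$.** Weakness of $p$ is a condition modulo $p^2$ of density $\sim p^{-2}$. Among these forms, $p^3\mid\Delta$ holds for only $O(X^n(X/p^3+1))$, which is negligible.

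Remove the other square factors $m^2$ as in §5, truncating at $m\le X^{\eta-\kappa}$. Summed over $p$, the lattice-point errors are $O(X^{n+\eta+\epsilon})$. The tails are $O(X^{n+1-\eta+\epsilon})$, by Theorem 2 applied to $pm$. Together with (Q2), this gives
$$\#\mathcal S\gg \frac{X^{n+1}}{P\log P}.$$

For $f\in\mathcal S$, let $K=\mathbb Q(\theta)$ with $f(\theta)=0$. The prime $p$ is odd, and the only multiple root of $f$ modulo $p$ is double, so $p^2\nmid\operatorname{disc}K$. Hence $\operatorname{disc}K=d$, and $|d|\asymp X^{2n-2}/P^2$.

**Each field occurs $O(1)$ times.** Suppose that $f,\tilde f\in\mathcal S$ have roots $\theta,\tilde\theta$ generating the same field $K$.

Assume first that $1,\theta,\tilde\theta,\theta\tilde\theta$ are linearly independent. The spaces $V_j=\langle\theta^i,\theta^i\tilde\theta:0\le i\le j\rangle$ satisfy $V_{j+1}=V_j+\theta V_j$, so they grow strictly until they equal $K$. Thus $V_{n-3}=K$.

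The generators of $V_{n-3}$ have bounded conjugates. They lie in the fractional ideal $(1,\theta)^{n-3}(1,\tilde\theta)$, whose norm is at least $|f_n|^{3-n}|\tilde f_n|^{-1}$. Comparing covolumes gives $|d|^{1/2}\ll X^{n-2}$, which is false for large $X$.

So $\theta$ and $\tilde\theta$ are related by a rational Möbius transformation. Hence $f\circ\gamma=c\tilde f$ as binary forms, where $\gamma$ is a primitive integer matrix and $c\in\mathbb Q^\times$. Taking discriminants,
$$(\det\gamma)^{n(n-1)}\Delta(f)=c^{2n-2}\Delta(\tilde f).$$

Suppose that $v_\ell(\det\gamma)=j\ge1$ for some prime $\ell$. The valuations of $\Delta(f)$ and $\Delta(\tilde f)$ are at most 2 and are congruent modulo $n-1$, so they are equal. Therefore $v_\ell(c)=jn/2$.

Put $\gamma$ in Smith normal form. After a $\mathrm{GL}_2(\mathbb Z)$-substitution in $f$, we get $v_\ell(f_i)\ge j(n/2-i)$. As $n\geq6$, this gives $\ell^3\mid f_0$ and $\ell^2\mid f_1$. Since $\Delta$ lies in the ideal $(f_0,f_1^2)$, we obtain $\ell^3\mid\Delta(f)$, a contradiction.

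Thus $\gamma\in\mathrm{GL}_2(\mathbb Z)$ and $c=\pm1$. The map $\gamma$ carries the roots of $\tilde f$ to those of $f$, and both sets of roots are bounded and uniformly separated. So $\gamma$ lies in a fixed finite set.

We have found $\gg X^{n+1-\kappa}/\log X$ fields with squarefree discriminant of size $O(X^{2(n-1-\kappa)})$. Letting $\kappa\to\eta$ proves Theorem 3. ∎
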